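\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Crit}{Crit}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\CY}{\mathrm{CY}}

\title[Type II singularities at nodal fibers]{Finite time singularities of the K\"ahler-Ricci flow at K-stable nodal fibers are of Type II}
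\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider K\"ahler-Ricci flows of complex dimension $n\geq 3$ which collapse in finite time along a Lefschetz fibration with K-stable fibers, at least one of them singular. For every initial metric, we show that the curvature blows up like $(T-t)^{-2+\frac2n+o(1)}$, and that the singularity model at each node is the complete Calabi-Yau metric on $\C^n$ with tangent cone $\C\times A_1$. The main new tool is a monotonicity formula attached to a single fiber.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $(M^n,(\omega_t)_{t\in[0,T)})$ be a maximal solution of the K\"ahler-Ricci flow
\[
\partial_t\omega_t=-\Ric(\omega_t)
\]
on a compact K\"ahler manifold, with $T<\infty$. The singularity is of Type I if $(T-t)\sup_M|\Rm|$ stays bounded, and of Type II otherwise.

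For $n=2$, only Type I singularities occur. This was proved in \cite{CHM} when the volume does not collapse, and in \cite{CCHZ,XZ} when the flow collapses a fibration over a curve. In the second case the difficulty lies at the singular fibers. These are nodal, and by \cite{CCHZ} the flow near them is modeled on the shrinker of \cite{BCCD}.

For $n\geq3$, Jian and Song \cite{JS3,JS4} proved Type I bounds for the scalar curvature and for the diameters of the contracted fibers. The full curvature can blow up faster. The examples of \cite{LTZ,MT} are K-unstable Fano manifolds, on which the flow shrinks to a point. In the presence of stability one expects better behavior: it is conjectured in \cite{JS1} that a flow which collapses a smooth fibration with K-polystable fibers is of Type I. This is proved there for $\IP^1$-bundles, and more general bundles are studied in \cite{JS2}.

A typical Fano fibration, however, has singular fibers, and in a general pencil these have nodes. In this paper we describe the flow near such fibers in every dimension $n\geq 3$, assuming that the fibers are K-stable. The answer differs from the one for surfaces. The singularity is always of Type II, and its model is the following Ricci-flat metric. Let $A_1=\{x_1^2+\dots+x_n^2=0\}\subset\C^n$, with its Stenzel cone metric.

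\begin{Theorem}[\cite{Li1,CR,Sz1,Sz2}]\label{thm:CY}
For $n\geq3$ there is a complete Calabi-Yau metric $\omega_{\CY}$ on $\C^n$ whose tangent cone at infinity is $\C\times A_1$. It is unique up to scaling and biholomorphism.
\end{Theorem}

Y.~Li \cite{Li2} showed by gluing that $\omega_{\CY}$ appears at the nodes of collapsing K3-fibered Calabi-Yau threefolds. This is the closest analogue of our result that we know. A gluing construction does not apply to an arbitrary solution of the flow, and our proof proceeds by a priori estimates.

\subsection{Statements of main results}

Let $n\geq3$, and let $\pi:M\to Y$ be a holomorphic map with connected fibers onto a compact Riemann surface, such that
\begin{equation}\label{eq:class}
[\omega_0]-Tc_1(M)=\pi^*[\omega_Y]
\end{equation}
for a K\"ahler metric $\omega_Y$. We assume that $\pi$ is a \emph{Lefschetz fibration}, meaning that its critical points are nondegenerate. They form a finite set $\Crit(\pi)$. Each fiber $X_y=\pi^{-1}(y)$ is then a Fano variety with at worst nodes. We assume that \emph{every fiber is K-stable}. Thus $X_y$ has finite automorphism group and a unique K\"ahler-Einstein metric $\omega_{\KE}$ \cite{BX,SSY,BBEGZ}. The only condition on $\omega_0$ is \eqref{eq:class}.

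\begin{maintheorem}\label{thm:main}
Under these assumptions, the following hold.
\begin{enumerate}[(i)]
\item On every compact subset of $M\setminus\Crit(\pi)$ we have $|\Rm|\leq C(T-t)^{-1}$. For $x\in X_y\setminus\Crit(\pi)$, the rescalings $(M,(T-t)^{-1}\omega_t,x)$ converge smoothly, on compact subsets of $\C\times (X_y)_{\reg}$, to the product of a flat metric and $\omega_{\KE}$.

\item If $\Crit(\pi)\neq\emptyset$, the singularity is of Type II. More precisely, there is $c>0$, and for each $\eta>0$ there is $C_\eta<\infty$, such that
\[
\frac{c}{(T-t)^{2-\frac2n}}\leq\sup_M|\Rm_{\omega_t}|\leq\frac{C_\eta}{(T-t)^{2-\frac2n+\eta}}.
\]

\item For each $p\in\Crit(\pi)$ there is a function $Q_p(t)=(T-t)^{-2+\frac2n+o(1)}$ such that any sequence $t_i\nearrow T$ has a subsequence along which
\[
(M,Q_p(t_i)\omega_{t_i},p)\to(\C^n,c_\infty\,\omega_{\CY},p_\infty)
\]
in the smooth pointed Cheeger-Gromov sense, for some $c_\infty>0$ and $p_\infty\in\C^n$. Moreover, $\sup_M|\Rm_{\omega_t}|$ is uniformly comparable to $\max_pQ_p(t)$.
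\end{enumerate}
\end{maintheorem}

Cubic hypersurfaces of dimension $2$, $3$ or $4$ with at worst nodes are K-stable \cite{OSS,LX,Liu}. This gives explicit examples.

\begin{Corollary}
Let $M$ be the blowup of $\IP^3$ along the base curve of a Lefschetz pencil of cubic surfaces. Let $H$ be the hyperplane class and $F$ the class of a fiber. For $0<a<b$, the flow starting from any K\"ahler metric in $aH+bF$ becomes singular at $T=a$. It satisfies $\sup_M|\Rm|=(T-t)^{-\frac43+o(1)}$, and its singularity model at each node is $(\C^3,\omega_{\CY})$.
\end{Corollary}

Indeed $c_1(M)=H+F$, so \eqref{eq:class} holds. In dimension three, Type II behavior therefore occurs for all metrics in an open cone of K\"ahler classes, and it persists when the pencil is deformed.

\begin{Remark}
For $n=2$ the exponent $2-\frac2n$ equals $1$, in agreement with \cite{CCHZ,XZ}. If $\Crit(\pi)=\emptyset$, part (i) gives the Type I bound conjectured in \cite{JS1}, in the case of K-stable fibers over a curve. We expect that $\eta$ can be removed from (ii), but we do not prove this. By \eqref{eq:Qp} below, it would suffice to show that the limiting metric on $Y$ has bounded density.
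\end{Remark}

\subsection{Outline of the paper}

In \S\ref{sec:prelim} we fix notation and state the results that we use. The scalar curvature bound reduces much of the problem to controlling the K\"ahler potential along the fibers. On a Fano manifold, this control comes from the monotonicity and coercivity of the Ding functional. On a single fiber of a fibration, the derivative of that functional contains an error term with no sign.

In \S\ref{sec:mono} we prove a substitute. It is a monotonicity formula for a weighted Monge-Amp\`ere energy at one fiber, and it uses neither stability nor symmetry. It is modeled on the soliton energy of Berman and Witt Nystr\"om \cite{BWN}; compare also the weighted volume of \cite{SZ}. Since there is no circle action, we replace the moment map by the exhaustion function of Ross and Witt Nystr\"om \cite{RWN}. The sign comes from a convexity argument in the spirit of Berndtsson and Lempert \cite{BL}.

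In \S\ref{sec:typeI} we combine this formula with K-stability to bound the potential. We then use Perelman's entropy to show that all limits at the Type I scale are products. As in \cite[\S5]{CCHZ}, uniformity in the basepoint comes from compactness of the conjugate heat kernels based at time $T$.

In \S\ref{sec:nodes} we descend from the Type I scale to the curvature scale at a node. We use a parabolic version of the iteration in \cite{Sz2,CS}, with the cone itself as the model and with explicit barriers near its singular set. Theorem \ref{thm:main} is deduced in \S\ref{sec:proof}.

\section{Preliminaries and notation}\label{sec:prelim}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\omega=\frac{\sqrt{-1}}{2\pi}g_{j\bar k}dz^j\wedge d\bar z^k$. Thus $\Ric(\omega)=-dd^c\log\omega^n$, $\Delta=\tr_\omega dd^c$, and $\Box=\partial_t-\Delta$. Set
\[
m=n-1,\qquad \tau=T-t,\qquad s=-\log\tau,\qquad V=(-K_{X_y})^m.
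\]
We omit $\pi^*$ from the notation, and take $t$ close to $T$. Constants $c,C>0$ do not depend on $t$ or on any basepoint, and $A\asymp B$ means $cB\leq A\leq CB$. Let $R$ be the scalar curvature, and let $\ee=\tr_{\omega_t}\omega_Y$. By \cite{JS3} and the parabolic Schwarz lemma \cite{SW},
\begin{equation}\label{eq:JS}
|R|\leq C\tau^{-1},\qquad \ee\leq C,\qquad \Box\ee\leq C\ee .
\end{equation}

Let $\theta=T^{-1}(\omega_0-\omega_Y)\in c_1(M)$, and choose a volume form $\Omega$ with $-dd^c\log\Omega=\theta$. Then
\[
\omega_t=\omega_Y+\tau\theta+dd^c\varphi,\qquad \partial_t\varphi=\log\frac{\omega_t^n}{\tau^m\Omega},\qquad \varphi(0)=0 .
\]
We write $d\nu_{x,t;t'}=K(x,t;\cdot,t')\,\omega_{t'}^n$ for the conjugate heat kernel measures.

\begin{Lemma}\label{lem:w}
As $t\nearrow T$, $\varphi$ converges uniformly to a continuous function $\varphi_T$ on $Y$, and $\omega_T:=\omega_Y+dd^c\varphi_T\geq c\,\omega_Y$. The function $w=\tau^{-1}(\varphi-\varphi_T)$ satisfies
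\begin{equation}\label{eq:w}
|\partial_sw|\leq C,\qquad \omega_t^n=\tau^me^{\partial_sw-w}\,\Omega .
\end{equation}
Moreover, $|\int\varphi_T\,d\nu_{x,t;t-\tau}-\varphi_T(x)|\leq C\tau$ for all $x\in M$.
\end{Lemma}

\begin{proof}
The function $v=\varphi+\tau\partial_t\varphi$ satisfies $\partial_tv=m-\tau R$ and $\Box v=\ee-1$. Both are bounded. Hence $|v-\varphi_T|\leq C\tau$ for a continuous function $\varphi_T$ on $M$, and the last assertion follows. We have $\partial_sw=\partial_t\varphi+w=\tau^{-1}(v-\varphi_T)$, which gives \eqref{eq:w}. In particular $|w|\leq Cs$, so $\varphi\to\varphi_T$. Passing to the limit in $\omega_t\geq c\,\omega_Y$ gives $\omega_T\geq c\,\omega_Y$. Thus $\varphi_T$ is plurisubharmonic on each fiber, hence constant there.
\end{proof}

We use the following estimates from \cite[\S\S3--5, 7]{Bam} and \cite{HN}.
\begin{enumerate}[(H1)]
\item $K\leq C(t-t')^{-n}$ and $|\nabla_xK|\leq C(t-t')^{-n-\frac12}$. For bounded $\chi$, we have $|\nabla_x\int\chi\,d\nu_{x,t;t'}|\leq C(t-t')^{-\frac12}\sup|\chi|$.
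\item If $\chi$ is $A$-Lipschitz for $\omega_{t'}$, then $\log\int e^\chi d\nu_{x,t;t'}\leq\int\chi\,d\nu_{x,t;t'}+CA^2(t-t')$.
\item There is a point $x'$, called a center, with $\int d_{t'}^2(x',\cdot)\,d\nu_{x,t;t'}\leq C(t-t')$ and
\[
K\leq C(t-t')^{-n}\exp\big(-c\,d_{t'}^2(x',\cdot)/(t-t')\big).
\]
The function $\log((t-t')^nK)$ is bounded in $L^2(\nu_{x,t;t'})$.
\end{enumerate}

Let $\mu_y$ be the probability measure on $X_y$ induced by $\Omega$. In Morse coordinates $x$ at a node, its density with respect to the Euclidean volume of the fiber is comparable to $|x|^{-2}$. This is uniformly integrable because $m\geq2$. In particular $\pi_*\Omega\asymp\omega_Y$. For a bounded $\theta$-psh function $\psi$ on a smooth fiber $X_y$, set
\begin{gather*}
\MA_y(\psi)=\frac{(\theta+dd^c\psi)^m}{V},\qquad L_y(\psi)=-\log\int_{X_y}e^{-\psi}d\mu_y,\\
E_y(\psi)=\frac1{nV}\sum_{j=0}^m\int_{X_y}\psi\,(\theta+dd^c\psi)^j\wedge\theta^{m-j}.
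\end{gather*}

\begin{Theorem}[\cite{PT,DGG}]\label{thm:PT}
The following hold uniformly over all regular values $y$ and all smooth $\theta$-psh functions $\psi$ on $X_y$.
\begin{enumerate}[(i)]
\item $L_y(\psi)-E_y(\psi)\geq c\,(\sup\psi-E_y(\psi))-C$.
\item If $-A\leq E_y(\psi)\leq\sup\psi\leq A$ and $\MA_y(\psi)\leq Ae^{-\psi}\mu_y$, then $|\psi|\leq C(A)$.
\end{enumerate}
\end{Theorem}

Part (i) is the uniform coercivity of the Ding functional near a K-stable fiber \cite{PT}, together with the compactness of $Y$. For (ii), the uniform Moser-Trudinger inequality of \cite{PT} bounds $e^{-\psi}$ in $L^2(\mu_y)$, and the uniform Ko\l odziej estimate of \cite{DGG} then applies.

Finally, fix finitely many charts on $Y$ whose translates give, at each $y_0\in Y$, a coordinate $z$ which vanishes at $y_0$ and is defined near the closure of $\D=\{|z|<1\}$. We arrange that $d_Y\leq|z-z'|\leq Cd_Y$. In \S\S\ref{sec:mono}--\ref{sec:typeI}, all coordinates on $Y$ are of this kind.

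\section{A monotonicity formula at a fiber}\label{sec:mono}

Fix $y_0\in Y$ and a coordinate $z$ centered at $y_0$. Let $G_0$ be a potential of $\omega_T$ near $\overline\D$ with $G_0(y_0)=0$ and $|G_0|\leq C$, and set $G=e^sG_0$. We identify metrics $\Psi$ on $-K_M$ with volume forms $e^{-\Psi}$, and write $\MA(\Psi)=\frac1{nV}(dd^c\Psi)^n$. Over $\D$, define
\[
\Phi=G+w-s-\log\Omega+\log(nV)-1,\qquad u=\partial_s\Phi .
\]
Then $\Phi$ is smooth, $dd^c\Phi=\tau^{-1}\omega_t$, and \eqref{eq:w} becomes
\begin{equation}\label{eq:flow}
\MA(\Phi)=e^{u-\Phi}.
\end{equation}

Choose a bounded function $E_*$ on $\D$ with $dd^cE_*=\frac1{nV}\pi_*\theta^n$. For a locally bounded psh metric $\Psi$ over $\D$, set $E[\Psi](y)=E_y(\Psi+\log\Omega)+E_*(y)$. By Stokes' theorem, $E[\Psi]$ extends to a subharmonic function on $\D$ with
\[
dd^cE[\Psi]=\pi_*\MA(\Psi).
\]
We write $E=E[\Phi]=G+E_y(w)+\log\tau+O(1)$, and denote by $\overline E(r)$ its mean over $\{|z|=r\}$. The goal of this section is the following estimate.

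\begin{Proposition}\label{prop:mono}
Let $0<r_1\leq r_2\leq1$ and $a=\min\{1,\int_{|z|<r_1}dd^cE\}$. Then
\[
\overline E(r_2)-\log r_2^2\geq\frac{a^2}{10}\log\frac{r_2^2}{r_1^2}-C .
\]
\end{Proposition}

\subsection{Envelopes}

Let $\gamma\leq0$ be $\log|z|^2$ times a cutoff function which equals $1$ near $0$ and is supported in $\{|z|<\frac12\}$. Set $\ell=\log|z|^2-\gamma$. Then $\ell$ is smooth, and $dd^c\ell$ extends by zero to $Y$. By \eqref{eq:JS}, we can take $\Lambda=c_0e^s$ so that $\tau^{-1}\omega_t-\lambda\,dd^c\ell$ is K\"ahler on $M$ for $0\leq\lambda\leq2\Lambda$. Let $p_\lambda$ be the largest quasi-psh function on $M$ with
\[
p_\lambda\leq0,\qquad \tau^{-1}\omega_t+dd^cp_\lambda\geq\lambda[X_{y_0}].
\]
It is concave and nonincreasing in $\lambda$. Also $p_\lambda\geq\lambda\gamma$, so $p_\lambda$ vanishes outside $\{|z|<\frac12\}$.

The function $p_\lambda-\lambda\gamma$ is the envelope of the obstacle $-\lambda\gamma$ for the K\"ahler form $\tau^{-1}\omega_t-\lambda\,dd^c\ell$. The envelope is bounded, so the obstacle can be replaced by a smooth truncation. The envelope is therefore $C^{1,1}$, and its Monge-Amp\`ere measure is that of the obstacle restricted to the contact set \cite{Tos}. Over $\D$, set
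\[
\Psi_\lambda=\Phi+p_\lambda-\lambda\log|z|^2,\qquad E_\lambda=E[\Psi_\lambda],\qquad H=\sup\{\lambda\in[0,\Lambda]:p_\lambda=0\}.
\]
For $0<\lambda\leq\Lambda$, it follows that
\[
\mathsf m_\lambda:=\MA(\Phi)-\MA(\Psi_\lambda)=\mathbf 1_{\{H<\lambda\}}\MA(\Phi).
\]
Since $E_y$ is monotone,
\begin{equation}\label{eq:Elambda}
E-\lambda\ell\leq E_\lambda\leq E-\lambda\log|z|^2 .
\end{equation}
Thus $\pi_*\mathsf m_\lambda-\lambda\delta_{y_0}$ is $dd^c$ of the nonnegative, compactly supported function $E-\lambda\log|z|^2-E_\lambda$. Hence $\mathsf m_\lambda$ has mass $\lambda$, and
\begin{equation}\label{eq:jensen}
\int\psi\,d\mathsf m_\lambda\geq\lambda\psi(y_0)\qquad\text{for every subharmonic $\psi$ on }\D .
\end{equation}
In particular, $H$ pushes $\MA(\Phi)$ forward to Lebesgue measure on $[0,\Lambda)$, plus an atom of mass at most $Ce^s$ at $\Lambda$.

\begin{Lemma}\label{lem:derivative}
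For $0<\lambda\leq\Lambda$, we have $\partial_s\int_0^\lambda E_{\lambda'}(y_0)\,d\lambda'=\int u\,d\mathsf m_\lambda$.
\end{Lemma}

\begin{proof}
Let
\[
\mathcal E(s,\lambda)=\frac1{(n+1)nV}\sum_{j=0}^n\int(p_\lambda-\lambda\gamma)\,(dd^c\Psi_\lambda)^j\wedge(dd^c(\Phi-\lambda\ell))^{n-j}
\]
be the energy of $\Psi_\lambda$ relative to $\Phi-\lambda\ell$. Both $p_\lambda$ and $\mathcal E$ depend only on the data over $\{|z|\leq\frac34\}$. A small variation of $(s,\lambda)$ can therefore be cut off outside this set, so that the K\"ahler class does not change. By \cite[Theorem B]{BB}, the derivative of the energy of an envelope with respect to the obstacle is the Monge-Amp\`ere measure of the envelope. Hence
\[
\delta\mathcal E=\int_{\pi^{-1}(\D)}\delta(\Phi-\lambda\log|z|^2)\,\MA(\Psi_\lambda)-\int_{\pi^{-1}(\D)}\delta(\Phi-\lambda\ell)\,\MA(\Phi-\lambda\ell).
\]
Set $\mathcal F=\lambda\int E\,dd^c\ell-\frac{\lambda^2}2\int\ell\,dd^c\ell-\mathcal E$. We have
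\[
\MA(\Phi-\lambda\ell)=\MA(\Phi)-\lambda\,dd^c\ell\wedge\MA_y(w),\qquad \partial_sE=\int_{X_y}u\,\MA_y(w).
\]
Therefore $\partial_s\mathcal F=\int u\,d\mathsf m_\lambda$, and
\[
\partial_\lambda\mathcal F=\int_\D(E\,dd^c\ell-\ell\,dd^cE)+\int_\D\log|z|^2\,dd^cE_\lambda=\overline E(1)+\int_\D\log|z|^2\,dd^cE_\lambda .
\]
Since $E_\lambda=E$ on $\partial\D$, the right side is $E_\lambda(y_0)$ by the Poisson-Jensen formula. Finally, $\mathcal F\to0$ as $\lambda\to0$.
\end{proof}

\subsection{The sign of the derivative}

Define
\[
\mathsf m=\int_0^\Lambda\mathsf m_\lambda\,e^{-\lambda}d\lambda=(e^{-H}-e^{-\Lambda})\MA(\Phi).
\]
We will show that $\int u\,d\mathsf m$ is nonnegative up to an integrable error. For $0<p\leq2$ and a bounded psh metric $\Psi$ over $\D$, let
\[
\mathcal L_p(\Psi)=-\log\inf\Big\{\int_{\pi^{-1}(\D)}|F|^pe^{-\Psi}\ :\ F\in\mathcal O(\D),\ F(y_0)=1\Big\}.
\]
The infimum is attained, by Montel's theorem and Fatou's lemma.

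We need the following known fact: \emph{if $\Psi^{(\operatorname{Re}\xi)}$ is jointly psh on $\pi^{-1}(\D)\times\C_\xi$, then $k\mapsto\mathcal L_p(\Psi^{(k)})$ is convex.} Indeed, $-\log\int_{X_z}e^{-\Psi^{(\operatorname{Re}\xi)}}$ is psh in $(z,\xi)$ by \cite{Ber,BP1}. Then $\mathcal L_p$ is the logarithm of the $L^p$ Bergman kernel of $\D$ for this weight. It is subharmonic in $\xi$ by the optimal $L^p$ extension theorem \cite{BP2,GZ}.

Given a minimizer $F$ for $\Phi$, write $\psi=p\log|F|$ and $\mathcal L=\mathcal L_p(\Phi)$. By \eqref{eq:flow},
\begin{equation}\label{eq:n}
\mathsf n:=e^{\psi-\Phi+\mathcal L}=e^{-(u-\psi-\mathcal L)}\MA(\Phi)
\end{equation}
is a probability measure.

\begin{Lemma}\label{lem:H}
We have $\int H\,d\mathsf n\leq1$, and $\int(u-\psi)\,d\mathsf n\leq\mathcal L+1+Ce^{-s}$.
\end{Lemma}

\begin{proof}
Let $\Phi^{(k)}$ be the upper semicontinuous regularization of $\sup_{0\leq\lambda\leq\Lambda}(\Phi+p_\lambda+\lambda k)$. This family is jointly psh, $\Phi^{(0)}=\Phi$, and $\Phi^{(k)}\geq\Phi+kH$.

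Since $p_\lambda\leq\lambda\log|z|^2+C(s)$, we have $\Phi^{(k)}\leq\Phi+C(s)$ on $\{|z|^2\leq e^{-k}\}$. The mean value inequality on this disc gives $\mathcal L_p(\Phi^{(k)})\leq k+C(s)$ for $k\geq0$. By convexity, $\mathcal L_p(\Phi^{(k)})\leq\mathcal L+k$. Using $F$ as a competitor, we obtain $-\log\int e^{-kH}d\mathsf n\leq k$. Letting $k\searrow0$ proves the first claim.

For the second, \eqref{eq:n} and Jensen's inequality give
\[
\int(u-\psi-\mathcal L-H)\,d\mathsf n\leq\log\int e^{-H}\MA(\Phi)\leq Ce^{-s}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:sign}
$\int u\,d\mathsf m\geq-Ce^{-s}$.
\end{Lemma}

\begin{proof}
Fix a large $s_1$. For $s\leq s_1$, set $p(s)=2e^{s-s_1}$ and $\mathcal L(s)=\mathcal L_{p(s)}(\Phi_s)$. This function is upper semicontinuous, again by Montel and Fatou. Using a minimizer at time $s$ as a competitor at time $s-\eta$, we find
\[
\mathcal L(s)-\mathcal L(s-\eta)\leq\log\int\exp\big(\Phi_s-\Phi_{s-\eta}-(1-e^{-\eta})\psi\big)\,d\mathsf n .
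\]
By monotone convergence and Lemma \ref{lem:H}, the upper left derivative of $\mathcal L$ is at most $\mathcal L+1+Ce^{-s}$. The Ohsawa-Takegoshi theorem on $\D$, together with $G(y_0)=0$ and $|w|\leq Cs$, gives $\mathcal L(s_1)\geq-Cs_1$. Integrating backwards from $s_1$,
\begin{equation}\label{eq:L}
\mathcal L(s)\geq-1-Cs_1e^{s-s_1}-Ce^{-s}.
\end{equation}

Next, apply the elementary inequality $AB\geq A-A\log A-e^{-B}$ with $A=e^{-H}-e^{-\Lambda}$ and $B=u-\psi-\mathcal L$, and integrate against $\MA(\Phi)$. Since $-\log A\geq H$, this gives
\[
\int(u-\psi-\mathcal L)\,d\mathsf m\geq\int_0^\Lambda(1+\lambda)(e^{-\lambda}-e^{-\Lambda})\,d\lambda-1\geq1-Ce^{-s}.
\]
We have $\int\psi\,d\mathsf m\geq0$ by \eqref{eq:jensen}, and $\mathsf m$ has mass at most $1$. With \eqref{eq:L}, we obtain $\int u\,d\mathsf m\geq-Cs_1e^{s-s_1}-Ce^{-s}$. The left side does not depend on $s_1$, so we may let $s_1\to\infty$.
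\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mono}]
Fix a large initial time $s_0$, and let $s(\lambda)\geq s_0$ be the first time at which $\Lambda\geq\lambda$. At that time, $\int_0^\lambda E_{\lambda'}(y_0)\,d\lambda'\geq-C(1+\lambda)^2$ by \eqref{eq:Elambda}. Integrate Lemma \ref{lem:derivative} from $s(\lambda)$ to $s$, and then against $e^{-\lambda}d\lambda$. By Fubini's theorem and Lemma \ref{lem:sign},
\begin{equation}\label{eq:monotone}
\int_0^\Lambda E_\lambda(y_0)\,(e^{-\lambda}-e^{-\Lambda})\,d\lambda\geq-C+\int_{s_0}^s\!\int u\,d\mathsf m\,ds'\geq-C .
\end{equation}
Subharmonicity and \eqref{eq:Elambda} give $E_\lambda(y_0)\leq\overline E(r)-\lambda\log r^2$ for every $r\leq 1$. Also $\overline E(r_1)\leq\overline E(r_2)-a\log(r_2^2/r_1^2)$. Taking $r=r_1$ for $\lambda<a$, and $r=r_2$ otherwise, yields
\[
E_\lambda(y_0)\leq\overline E(r_2)-\lambda\log r_2^2-(a-\lambda)_+\log(r_2^2/r_1^2).
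\]
We insert this into \eqref{eq:monotone}. The weight $e^{-\lambda}-e^{-\Lambda}$ has mass $1-O(e^{-s})$, has first moment at most $1$, and exceeds $\frac15$ on $[0,1]$. Since $|E|\leq Ce^s$, the claim follows.
\end{proof}

\section{The Type I scale}\label{sec:typeI}

\subsection{The scale of the base}

Let $\kappa=10^{-3}$, and define
\[
\rho(y,t)=\inf\{r>0:\omega_T(\overline B_{Y}(y,r))\geq\kappa\tau\}.
\]
This function is positive and $1$-Lipschitz in $y$. By Lemma \ref{lem:w}, $\rho^2\leq C\tau$. We do not yet know that $\rho$ is close to $\sqrt\tau$, so we need a Schwarz lemma adapted to it.

\begin{Lemma}\label{lem:schwarz}
$\tau\,\ee(x,t)\leq C\rho(\pi(x),t)^2$.
\end{Lemma}

\begin{proof}
Let $\Gamma_y=\log d_Y^2(\cdot,y)+O(1)$ be the Green function, with $dd^c\Gamma_y=\delta_y-\omega_Y/\int_Y\omega_Y$. Set $F_y(x,t)=\int\Gamma_y\,d\nu_{x,t;t-\tau}$. By the Poincar\'e-Lelong formula,
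\begin{equation}\label{eq:duhamel}
\frac{d}{dt'}\int\Gamma_y\,d\nu_{x,t;t'}=-n\int_{X_y}K(x,t;\cdot,t')\,\omega_{t'}^m+\frac1{\int_Y\omega_Y}\int\ee\,d\nu_{x,t;t'}.
\end{equation}
Here $\int_{X_y}\omega_{t'}^m=V(T-t')^m$. Integrating \eqref{eq:duhamel} and using (H1) gives
\begin{equation}\label{eq:Fy}
\Gamma_y(x)\leq F_y(x,t)+C\tau,\qquad\int\Gamma_y\,d\nu_{x,t;t-3\tau}\leq F_y(x,t)+C .
\end{equation}
Integrating \eqref{eq:duhamel} over $[0,t-\tau]$ and differentiating in $x$ gives
\[
|\nabla F_y|\leq C+C\int_\tau^Tk^{-n-\frac12}(k+\tau)^{m}dk\leq C\tau^{-\frac12}.
\]

The smooth function $e^{\Gamma_y}$ satisfies $dd^ce^{\Gamma_y}\geq(c-Ce^{\Gamma_y})\omega_Y$, so $\Box e^{\Gamma_y}\leq-c\,\ee+Ce^{\Gamma_y}$. Since $\Box\ee\leq C\ee$, it follows that
\[
\tau\,\ee(x,t)\leq C\int e^{\Gamma_y}d\nu_{x,t;t-\tau}\leq C\int e^{F_y(\cdot,t-\tau)}d\nu_{x,t;t-\tau}\leq Ce^{F_y(x,t)}
\]
for every $y$. The last two steps use \eqref{eq:Fy} and (H2).

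Now $\varphi_T=\int_Y\Gamma_y\,\omega_T(dy)$ up to a constant. By Lemma \ref{lem:w},
\[
\int_Y\big(F_y(x,t)-\Gamma_y(x)\big)\,\omega_T(dy)\leq C\tau .
\]
The integrand is at least $-C\tau$ everywhere. On $\overline B_Y(\pi(x),\rho)$, which has mass at least $\kappa\tau$, it is at least $\log(\tau\ee/\rho^2)-C$. This proves the lemma.
\end{proof}

\subsection{The potential is bounded}

Given $(y_0,t)$, write $\rho_0=\rho(y_0,t)$, $\zeta=z/\rho_0$ and $D_r=\{|\zeta|<r\}$. Let $\widetilde G\leq0$ be the Green potential of $\tau^{-1}\omega_T$ on $D_1$. Its mass is at most $\kappa$, and $G-\widetilde G$ is harmonic. Set $W=w-\log(\rho_0^2/\tau)$.

\begin{Proposition}\label{prop:C0}
$|W|+|\widetilde G|\leq C$ over $D_{1/4}$.
\end{Proposition}

\begin{proof}
Over $D_1$, \eqref{eq:w} gives
\begin{equation}\label{eq:vol}
\MA(\Phi)\asymp e^{-W}\mu_y\wedge dd^c|\zeta|^2 .
\end{equation}
We also have $\MA(\Phi)=|\nabla\zeta|^{-2}\MA_y(W)\wedge dd^c|\zeta|^2$, where the norm is that of $\tau^{-1}\omega_t$. Since $\rho\leq2\rho_0$ on $D_1$, Lemma \ref{lem:schwarz} gives $|\nabla\zeta|\leq C$. Hence
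\begin{equation}\label{eq:fiberMA}
\MA_y(W)\leq Ce^{-W}\mu_y .
\end{equation}
Integrating over $X_y$ shows that $L_y(W)\leq C$. By Theorem \ref{thm:PT}(i),
\begin{equation}\label{eq:upper}
E_y(W)+c\,\big(\sup\nolimits_{X_y}W-E_y(W)\big)\leq L_y(W)+C\leq C .
\end{equation}
The subharmonic function
\[
\widetilde E:=E-(G-\widetilde G)-\log\rho_0^2=\widetilde G+E_y(W)+O(1)
\]
is therefore bounded above on $D_1$.

For a lower bound, we apply Proposition \ref{prop:mono} with center $\zeta_1\in D_{1/2}$ and $r_2=\rho_0/4$. For $r\leq\frac14$ and $a=\min\{1,\int_{|\zeta-\zeta_1|<r}dd^c\widetilde E\}$, it gives
\begin{equation}\label{eq:lower}
\frac1{2\pi}\int_0^{2\pi}\widetilde E\big(\zeta_1+\tfrac14e^{\sqrt{-1}\alpha}\big)\,d\alpha-\widetilde G(\zeta_1)\geq\frac{a^2}{10}\,|\log r^2|-C .
\end{equation}
By averaging, every disc of radius $r/2$ centered in $D_{1/3}$ contains a point $\zeta_1$ with $\widetilde G(\zeta_1)\geq\kappa\log r^2-C$. This has two consequences. Taking $r=\frac14$ shows that $\sup_{D_{3/4}}\widetilde E\geq-C$, so $\widetilde E$ is bounded in $L^1(D_{1/2})$. Taking $r$ small gives $a^2\leq10\kappa+C|\log r|^{-1}$. Thus $dd^c\widetilde E$ has mass at most $\frac15$ on all discs of a fixed small radius centered in $D_{1/3}$. The Riesz decomposition and Jensen's inequality now bound $e^{-\widetilde E}$ in $L^2(D_{1/3})$.

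By \eqref{eq:vol}, \eqref{eq:upper} and $\widetilde G\leq0$,
\[
0\leq dd^c\widetilde E\leq Ce^{-L_y(W)}dd^c|\zeta|^2\leq Ce^{-\widetilde E}dd^c|\zeta|^2 .
\]
Hence $|\widetilde E|\leq C$ on $D_{1/4}$. Both $\widetilde G$ and $E_y(W)$ are bounded above, so both are bounded there. Then \eqref{eq:upper} bounds $\sup_{X_y}W$. Theorem \ref{thm:PT}(ii) and \eqref{eq:fiberMA} bound $W$ on the smooth fibers, and hence on all fibers by continuity.
\end{proof}

Consider the rescaled flow $\widehat\omega_{\hat t}=\tau^{-1}\omega_{t+\tau\hat t}$ for $\hat t\in[-2,\frac12]$. Over $D_{1/4}$,
\[
\widehat\omega=(1-\hat t)\theta+dd^c\widehat\varphi,\qquad\widehat\varphi=\widetilde G+(1-\hat t)\big(w(t+\tau\hat t)-\log(\rho_0^2/\tau)\big).
\]
By Proposition \ref{prop:C0} and \eqref{eq:w}, $\widehat\varphi$ and $\partial_{\hat t}\widehat\varphi$ are bounded. Moreover $w=\log(\rho^2/\tau)+O(1)$ on all of $M$, so $\rho$ changes by a bounded factor during this time interval. In particular $|\nabla\zeta|_{\widehat\omega}\leq C$ throughout.

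\begin{Lemma}\label{lem:metric}
Over $D_{1/8}$ and for $\hat t\in[-1,\frac12]$,
\[
\widehat\omega\geq c\,(\omega_0+dd^c|\zeta|^2),\qquad\widehat\omega^n\asymp\rho_0^{-2}\Omega .
\]
Outside any fixed neighborhood of $\Crit(\pi)$, we have $\widehat\omega\asymp\omega_0+dd^c|\zeta|^2$, with uniform interior bounds on all derivatives.
\end{Lemma}

\begin{proof}
The volume bound is \eqref{eq:vol}. Let $S=\tr_{\widehat\omega}\omega_0$. Then $\Box\log S\leq CS$ and $\Box\widehat\varphi\geq cS-C$, so $\Box(\log S-A\widehat\varphi)\leq C-S$ for large $A$. Let $\chi(\zeta,\hat t)$ be a cutoff function vanishing on the parabolic boundary. Since $|\nabla\zeta|\leq C$, we have $\Box\log\chi^2\leq C\chi^{-2}$. Thus $\chi^2S\leq C$ at a maximum of $\log(\chi^2S)-A\widehat\varphi$, and hence everywhere.

Away from $\Crit(\pi)$ we have $(\omega_0+dd^c|\zeta|^2)^n\asymp\rho_0^{-2}\Omega$, which gives the upper bound. The metrics are then uniformly Euclidean in charts consisting of $\zeta$ and fiber coordinates, so the interior estimates of \cite{ShW} apply.
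\end{proof}

\subsection{All limits are products}

Below, convergence is understood by means of smooth trivializations of $\pi$ near compact subsets of the regular part of a fiber.

\begin{Proposition}\label{prop:product}
Let $y_i\to y$, $t_i\nearrow T$ and $X=X_y$, and let $z_i$ be a coordinate centered at $y_i$. After passing to a subsequence, there are $\epsilon_i\asymp\rho(y_i,t_i)$ such that, with $\zeta=z_i/\epsilon_i$,
\[
\tau_i^{-1}\omega_{t_i}\to dd^c|\zeta|^2+\omega_{\KE}\qquad\text{in }C^\infty_{\mathrm{loc}}(\C\times X_{\reg}).
\]
\end{Proposition}

\begin{proof}
Let $\mathcal K$ be the set of all limits $(y,\nu)$ of pairs $(\pi(x_j),\nu_{x_j,t_j;\cdot})$ with $t_j\nearrow T$. It is compact for locally smooth convergence on $M\times[0,T)$, and it surjects onto $Y$. Write $d\nu_t=e^{-f}(\tau^{-1}\omega_t)^n/(nV)$ and $\mathcal N_\nu(t)=\int f\,d\nu_t$. Up to an additive constant this is the Nash entropy. It is bounded, nondecreasing in $t$, and continuous on $\mathcal K$.

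Choose $(y_i,\nu^i)\in\mathcal K$. We first assume that
\begin{equation}\label{eq:pinch}
\mathcal N_{\nu^i}(T-A^{-1}\tau_i)-\mathcal N_{\nu^i}(T-A\tau_i)\to0\qquad\text{for every }A>1 .
\end{equation}
Under this assumption we prove the proposition, and also that $\mathcal N_{\nu^i}(t_i)\to1$.

\smallskip
\emph{Step 1: the limit is a shrinker.} Let $y_i'$ be the image in $Y$ of a center of $\nu^i_{t_i}$, and let $\rho_i=\rho(y_i',t_i)$. By Lemma \ref{lem:schwarz}, $\log(\rho_i^2+d_Y^2(\cdot,y_i'))$ is $C$-Lipschitz for $\tau_i^{-1}\omega_{t_i}$. By \eqref{eq:duhamel} and (H3),
\[
\Gamma_{y_i'}(y_i)\leq\int\Gamma_{y_i'}\,d\nu^i_{t_i}+C\leq\log\rho_i^2+C .
\]
Thus $d_Y(y_i,y_i')\leq C\rho_i$.

For now, let $\zeta$ be the coordinate at $y_i'$ divided by $\rho_i$. Along a subsequence, $\rho(\cdot,t_i)/\rho_i$ converges to a Lipschitz function $\rho_\infty$ on $\C$. Let $D$ be the component of $\{\rho_\infty>0\}$ containing $0$. By Lemma \ref{lem:metric}, the rescaled flows subconverge smoothly on $Z=D\times X_{\reg}$. The limit $\omega$ at time $\hat t=0$ has locally bounded potentials on $D\times X$, has bounded scalar curvature, and satisfies $|\nabla\zeta|\leq C\rho_\infty$.

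The metric $|d\zeta|/\rho_\infty$ on $D$ is complete, and its distance function $d_\infty$ from $0$ is controlled by the rescaled distance from the center. Small neighborhoods of the nodes have small volume by \eqref{eq:vol}. So (H3) shows that no mass is lost. The measures $\nu^i_{t_i}$ converge to a probability measure $d\nu=e^{-f}\omega^n/(nV)$ on $Z$, whose density is positive by the strong maximum principle. Moreover,
\[
f\geq c\,d_\infty^2-C,\qquad\mathcal N_{\nu^i}(t_i)\to\bar f:=\int f\,d\nu .
\]
By \eqref{eq:pinch} and Perelman's formula \cite[Proposition 5.2]{Bam}, we have $\Ric(\omega)+dd^cf=\omega$, and $\xi=\nabla^{1,0}f$ is holomorphic. Consequently $\Delta f-|\nabla f|^2+f$ is constant, and $|\nabla f|^2\leq f+C$.

\smallskip
\emph{Step 2: the soliton field.} The variety $X$ is normal with finite automorphism group. Hence $X_{\reg}$ has no nonconstant holomorphic functions and no nonzero holomorphic vector fields. It follows that $\xi=h(\zeta)\partial_\zeta$ for a holomorphic function $h\not\equiv0$ on $D$.

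The flow of $J\nabla f$ preserves $f$. Along the flow of $\nabla f$, the function $f$ increases at most exponentially. By the lower bound for $f$, both flows are complete on $D$. Moreover the orbits of $J\nabla f$ and the backward orbits of $\nabla f$ are relatively compact. A plane domain with a nontrivial holomorphic $\C$-action is $\C$ or a punctured plane, and the action is affine. After a translation, we conclude that
\[
D=\C,\qquad\xi=b\,\zeta\partial_\zeta,\qquad b>0 .
\]
On $\{\zeta=0\}$, the function $f$ is a constant $f_0$, and $\Delta f=b$. Thus $\Delta f-|\nabla f|^2+f=f_0+b$.

Since $\omega$ has locally bounded potentials, the usual logarithmic cutoffs around the singular set have Dirichlet energy tending to zero locally. By (H2), $\nu(\{|\zeta|>A\})$ decays faster than any power of $A$. We may therefore integrate by parts on $Z$, and we obtain $\bar f=f_0+b$.

\smallskip
\emph{Step 3: splitting.} Write $\omega=\theta|_X+dd^c\phi$, where $\phi$ is locally bounded and invariant under rotation of $\zeta$. Set $k=\log|\zeta|^2$. Then $f-f_0=b\,\partial_k\phi$. For each $\lambda>0$, the function $\inf_k(\phi-\lambda k)$ is bounded and $\theta$-psh on $X$. On $X_{\reg}$ it is a potential of the reduced metric at the level $\partial_k\phi=\lambda$. Every reduced metric therefore has volume $V$. Hence $\partial_k\phi$ pushes $\omega^n/(nV)$ forward to Lebesgue measure on $(0,\infty)$. This gives
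\[
e^{-f_0}=b,\qquad\bar f=f_0+1 .
\]
Comparing with Step 2, we find $b=1$ and $\bar f=1$. Bochner's formula now reads
\[
(\Delta-\operatorname{Re}\xi)|\nabla\zeta|^2=|\nabla\nabla\zeta|^2+(1-b)|\nabla\zeta|^2=|\nabla\nabla\zeta|^2 .
\]
For any cutoff $\chi$, it implies $\int\chi^2|\nabla\nabla\zeta|^2d\nu\leq C\int|\nabla\chi|^2|\nabla\zeta|^2d\nu$. Since $|\nabla\zeta|\leq C(1+|\zeta|)$, we conclude that $d\zeta$ is parallel. The dual vector field is holomorphic, so it is a constant multiple of $\partial_\zeta$. Thus $\omega$ is a product. The factor on $X$ is K\"ahler-Einstein with bounded potential, so it equals $\omega_{\KE}$. Since $D=\C$ and $\zeta(y_i)$ is bounded, we may recenter at $y_i$ and normalize $\zeta$.

\smallskip
\emph{Step 4: proof of \eqref{eq:pinch}.} For a constant sequence $(y,\nu)$, \eqref{eq:pinch} holds by monotonicity. Steps 1--3 then show that $\mathcal N_\nu(t)\nearrow1$ at every point of $\mathcal K$. By Dini's theorem the convergence is uniform. Hence \eqref{eq:pinch} holds for every sequence.
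\end{proof}

\begin{Corollary}\label{cor:rho}
For every $\eta>0$, we have $c_\eta\tau^{1+\eta}\leq\rho(y,t)^2\leq C\tau$.
\end{Corollary}

\begin{proof}
Fix a compact subset of $M\setminus\Crit(\pi)$ which meets every fiber. On this set, $\ee\asymp\rho^2/\tau$ by Lemma \ref{lem:metric}. Moreover, $\partial_s\log\ee$ is the Ricci curvature of $\tau^{-1}\omega_t$ in the direction normal to the fiber. This tends to zero uniformly by Proposition \ref{prop:product}. Thus $\log\ee=o(s)$.
\end{proof}

\section{Nodes}\label{sec:nodes}

Fix $p\in\Crit(\pi)$. Choose coordinates $x\in\C^n$ at $p$ and $z$ at $\pi(p)$ in which $z=q(x):=\sum x_j^2$.

\subsection{The local model}

Set
\[
\beta=\frac{n-2}{n-1},\qquad r=|x|^\beta,\qquad\Psi=|\zeta|^2+r^2,
\]
and consider the hypersurfaces
\[
\mathcal X_{a,\epsilon}=\{(\zeta,x)\in\C\times\C^n:q(x)=a+\epsilon\zeta\}.
\]
They are smooth for $(a,\epsilon)\neq(0,0)$. On $\mathcal X_{0,0}=\C\times A_1$, the form $dd^c\Psi$ is the Ricci-flat cone metric. Let $dV$ be the volume form on $\mathcal X_{a,\epsilon}$ given by the Poincar\'e residue, normalized so that $dV=(dd^c\Psi)^n$ on the cone.

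On a level set of $q$, the form $(dd^c|x|^2)^m$ is a constant times $|x|^2$ times the residue volume form, and $|\partial|x|^2|^2=|x|^2-|q|^2/|x|^2$. Since $m(1-\beta)=1$, this gives
\begin{equation}\label{eq:sub}
n\,dd^c|\zeta|^2\wedge(dd^cr^2)^m=\Big(1+\frac{1-\beta}\beta\,\frac{|q|^2}{|x|^4}\Big)dV\geq dV\qquad\text{on }\mathcal X_{a,\epsilon}\cap\{x\neq0\}.
\end{equation}

We measure the distance from the cone by
\[
\sigma=|a|^{\frac\beta2}+|\epsilon|^{1-\frac2n}.
\]
The substitution $(\zeta,x)\mapsto(\lambda\zeta,\lambda^{1/\beta}x)$ replaces $\sigma$ by $\sigma/\lambda$. Let
\[
P_\lambda=\{(\zeta,x,t)\in\mathcal X_{a,\epsilon}\times(-\lambda^2,0]:|\zeta|<\lambda,\ r<\lambda\}.
\]
A \emph{solution} is a smooth, strictly psh function $\phi$ on $P_1$, for some $a$ and some $\epsilon\neq0$, with
\[
\partial_t\phi=\log\frac{(dd^c\phi)^n}{dV}.
\]
We use three known facts.
\begin{enumerate}[(F1)]
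\item Let $\psi$ be a local potential of $\omega_{\KE}$ at the node. After a linear change of $x$ and $z$ preserving the relation $z=q(x)$, there are pluriharmonic functions $h_\lambda$ with
\[
\sup_{A_1\cap\{r\leq\lambda\}}|\psi-h_\lambda-r^2|=o(\lambda^2)\qquad\text{as }\lambda\to0 .
\]
For $n=3$ this is orbifold regularity. In general it is the extension in \cite{CS} of the theorem of Hein and Sun \cite{HS}. It applies because the fiber is a limit of K\"ahler-Einstein manifolds \cite{SSY}, with tangent cone $A_1$ at the node \cite{HS,LWX}.

\item The homogeneous harmonic functions on $A_1$ of degree at most $2$ are spanned by $1$, by the real and imaginary parts of the $x_j$, which have degree $\frac1\beta>1$, and by the functions
\[
u_A=\tfrac{d}{dk}\big|_{k=0}|e^{\sqrt{-1}kA}x|^{2\beta},\qquad A\in\mathfrak{so}(n).
\]
See \cite[Theorem 2.14]{HS} and \cite{Sz2}.

\item A solution of the parabolic Monge-Amp\`ere equation which is sufficiently $C^0$-close to a fixed smooth solution is $C^{2,\alpha}$-close to it in the interior \cite{Wang}.
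\end{enumerate}
Away from $\{x=0\}$, $\mathcal X_{a,\epsilon}$ is locally identified with the cone by volume-preserving biholomorphisms which are $O(\sigma)$-close to the identity. So (F3) and Schauder estimates have the following consequence. If $|\phi-\Psi|\leq\delta$ and $\sigma\leq\delta$ with $\delta$ small, then all derivatives of $\phi-\Psi$ are $O(\delta)$ on any fixed compact subset of $P_1\cap\{x\neq0\}$.

\subsection{Improvement of closeness to the cone}

\begin{Proposition}\label{prop:improve}
There are $\vartheta\in(0,\frac14)$ and $\delta_0>0$ with the following property. Let $\phi$ be a solution with $|\phi-\Psi|\leq\delta$, where $\sigma^{1/8}\leq\delta\leq\delta_0$. Then there are $T_1>0$, $T_2\in\mathbb R_+\cdot SO(n,\C)$, a constant $b$ and a pluriharmonic polynomial $h$, with $|T_1-1|+|T_2-I|+|b|\leq C\delta$, such that
\[
\phi'(\zeta,x,t)=\vartheta^{-2}(\phi-h-bt)(\vartheta T_1\zeta,\vartheta^{1/\beta}T_2x,\vartheta^2t)
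\]
is a solution with $|\phi'-\Psi|\leq\frac\delta2$. Its parameter is $\sigma'=\vartheta^{-1}\sigma(1+O(\delta))$.
\end{Proposition}

\begin{proof}
Consider solutions $\phi_i$ with $\delta_i\to0$ and $\sigma_i\leq\delta_i^8$. It suffices to prove the conclusion along a subsequence, with $\vartheta$ and $C$ depending only on $n$. By (F3), the functions $v_i=(\phi_i-\Psi)/\delta_i$ subconverge smoothly on the regular part of the cone. The limit $v$ solves the heat equation and satisfies $|v|\leq1$.

The singular set has real codimension at least four, so $v$ is a weak solution across it. In particular $v$ is continuous. By separation of variables and (F2), there is $\alpha=\alpha(n)>0$ such that
\begin{equation}\label{eq:expansion}
v=h_0+b_1|\zeta|^2+b_2r^2+u_A+(b_1+mb_2)t+O(\lambda^{2+\alpha})\qquad\text{on }P_\lambda,\quad\lambda\leq\tfrac12 .
\end{equation}
Here $h_0$ is the real part of a linear combination of $1,\zeta,\zeta^2,x_1,\dots,x_n$, and all constants are bounded in terms of $n$.

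We claim that $v_i\to v$ uniformly on $P_{1/2}$, including near $\{x=0\}$. Fix $\eta>0$. For $|\zeta_0|\leq\frac12$ and $t_0\in[-\frac14,0]$, set $v_0=v(\zeta_0,0,t_0)$ and $N=|\zeta-\zeta_0|^2+t_0-t$. By uniform continuity, there are $L\geq32$ and $r_0>0$, independent of $(\zeta_0,t_0)$, such that $3Lr_0^2\leq\eta$ and $|v-v_0|\leq\eta+LN$ on
\[
\mathcal D=\{r\leq r_0,\ N\leq\tfrac1{16},\ t\leq t_0\}.
\]
Let $B=3\eta+LN-3Lr^2$. For large $i$, we have $|v_i-v_0|\leq B$ where $r=r_0$ or $N=\frac1{16}$. We will show that $|v_i-v_0|\leq B+o(1)$ on $\mathcal D$. Evaluating at $N=0$ then proves the claim. We drop the index $i$.

\smallskip
\emph{Lower bound.} Suppose $\phi-\Psi-\delta(v_0-B)$ has a negative minimum on $\mathcal D$. This function is a smooth function minus a positive multiple of $|x|^{2\beta}$, and $\beta<1$. Comparing its values at $\pm x$ shows that the minimum is not at $x=0$. At the minimum, \eqref{eq:sub} gives
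\[
L\delta\geq\partial_t\phi\geq\log\big((1-L\delta)(1+3L\delta)^m\big).
\]
This is false for small $\delta$.

\smallskip
\emph{Upper bound.} Let $r_1=\sigma^{1/4}$ and $k(r)=(1-3L\delta)r^2+4r_1^3/r$. In the function $\Psi+\delta(v_0+B)$, replace the term $(1-3L\delta)r^2$ by $k(\max\{r,r_1\})$, and call the result $\Psi^+$. This raises the function by at most $5r_1^2=o(\delta)$. Suppose $\phi-\Psi^+$ has a positive maximum on $\mathcal D$.

Since $k'(r_1)<0$, the function $k(\max\{r,r_1\})$ has a local maximum at every point with $r\leq r_1$. The strictly psh function $\phi$ has no local maximum on a level set of $\zeta$. So the maximum lies in $\{r>r_1\}$.

At such a point, $|a+\epsilon\zeta|^{\beta/2}+|\epsilon|^{1-2/n}\leq C\sigma^{1/2}\leq C\sigma^{1/4}r$. After translating $\zeta$ and rescaling by $r$, the hypersurface is therefore $O(\sigma^{1/4})$-close to the cone. On the cone, $\Delta r^{-1}=-c\,r^{-3}$ with $c>0$, because $m\geq2$. Hence $r^{-1}$ is also superharmonic for $dd^c\Psi$ at our point. By the concavity of $\log\det$,
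\[
-L\delta\leq\partial_t\phi\leq\log\frac{(dd^c\Psi)^n}{dV}+\tr_{dd^c\Psi}dd^c(\Psi^+-\Psi)\leq(1-3m)L\delta+O(\sigma^{1/4}).
\]
This is false, since $\sigma^{1/4}\leq\delta^2$. The claim follows.

\smallskip
Now take $h=\delta h_0$. Choose $T=(T_1,T_2)$ so that
\[
\Psi\circ T^{-1}=\Psi+\delta(b_1|\zeta|^2+b_2r^2+u_A)+O(\delta^2).
\]
The map $T$ multiplies $dV$ by a constant. Hence $\phi'$ is a solution for a unique $b$, and $b=\delta(b_1+mb_2)+O(\delta^2)$. By \eqref{eq:expansion} and the claim, $|\phi'-\Psi|\leq C\vartheta^\alpha\delta+o(\delta)$. We fix $\vartheta$ with $C\vartheta^\alpha\leq\frac14$.
\end{proof}

We decrease $\delta_0$ so that $\sigma'\geq2\sigma$, and so that the consequence of (F3) applies on the set $P_{3/4}\cap\{r\geq\vartheta/20\}$.

\subsection{The iteration}

\begin{Lemma}\label{lem:start}
There is $\lambda>0$ such that the following holds for all $y$ near $\pi(p)$ and $t$ near $T$. For some $\epsilon\asymp\rho(y,t)$, use the coordinates $\zeta=(z-z(y))/(\lambda\epsilon)$ and $\lambda^{-1/\beta}x$. Then the flow $(\lambda^2\tau)^{-1}\omega_{t+\lambda^2\tau\hat t}$ equals $dd^c\phi_0$ for a solution $\phi_0$ with
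\[
|\phi_0-\Psi|\leq\delta_0,\qquad|\nabla\zeta|+|\partial_{\hat t}\phi_0|\leq C,\qquad\sigma_0\asymp|z(y)|^{\frac\beta2}+\rho(y,t)^{1-\frac2n}.
\]
\end{Lemma}

\begin{proof}
It suffices to treat a subsequence of any given sequence $y_i\to\pi(p)$, $t_i\nearrow T$, with $\lambda$ independent of the sequence. Take $\epsilon_i$ and $\zeta$ from Proposition \ref{prop:product}. Near $p$, let $\phi_i(0)$ be $\widehat\varphi$ plus a local potential of $\theta$. Extend it in time by $\partial_{\hat t}\phi_i=\log(\widehat\omega^n/dV)$. Then $dd^c\phi_i=\widehat\omega$. By Lemma \ref{lem:metric} and \eqref{eq:JS}, $\phi_i$ and its first two time derivatives are bounded.

Away from $\{x=0\}$, the $\phi_i$ subconverge smoothly to
\[
\phi_\infty=|\zeta|^2+\psi(x)+h(\zeta)+\hat t\,F(x)+O(\hat t^2).
\]
Here $h$ is harmonic, and $F$ is the logarithm of the volume density of the product metric. The Einstein equation shows that $F+\psi$ is pluriharmonic, so $F$ is continuous. By (F1) and the continuity of the Monge-Amp\`ere operator under uniform convergence, $F(0)=0$. Hence, for a small fixed $\lambda$, the function $\phi_\infty$ is within $\frac14\delta_0\lambda^2$ of $\Psi$ on $P_{2\lambda}$, modulo a pluriharmonic function. We subtract this function from $\phi_i$.

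It remains to control $\phi_i$ near $\{x=0\}$. On each level set of $\zeta$, \eqref{eq:fiberMA} and \eqref{eq:sub} give $(dd^c\phi_i)^m<(A\,dd^cr^2)^m$ for a fixed $A$. As in the lower bound above, $\phi_i-Ar^2$ has no local minimum there. On the part of the level set where $r\leq r_0$, we therefore have
\[
\min_{r=r_0}\phi_i-Ar_0^2\leq\phi_i\leq\max_{r=r_0}\phi_i .
\]
We take $r_0$ small and then $i$ large, and rescale by $\lambda$.
\end{proof}

We now apply Proposition \ref{prop:improve} repeatedly, with $\delta_{k+1}=\max\{\frac12\delta_k,\sigma_{k+1}^{1/8}\}$. This produces solutions $\phi_k$ with $|\phi_k-\Psi|\leq\delta_k$ for $0\leq k\leq\bar k$, where $\bar k$ is the last index with $\sigma_{\bar k}^{1/8}\leq\delta_0$. Since $\sigma_{k+1}\geq2\sigma_k$,
\begin{equation}\label{eq:delta}
\delta_k\leq\delta_0\max\{2^{-k},2^{-(\bar k-k)/8}\}.
\end{equation}
In particular $\sum\delta_k\leq C$. The products of the maps $T$, their inverses, and the sums of the constants $b$ are therefore bounded. Hence
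\begin{equation}\label{eq:stages}
\vartheta^{\bar k}\asymp\sigma_0,\qquad\sigma_{\bar k}\asymp1,\qquad|\nabla\zeta|+|\partial_t\phi_k|\leq C\quad\text{at every stage }k .
\end{equation}
The metric at stage $k$ is $(\lambda^2\vartheta^{2k}\tau)^{-1}\omega$.

\begin{Lemma}\label{lem:bernstein}
At every stage, $|\nabla x|\leq C$ on $P_{1/2}$.
\end{Lemma}

\begin{proof}
We have $\Box|x|^2=-|\nabla x|^2$ and $\Box|\nabla x|^2=-|\nabla\nabla x|^2$. Let $\chi(\zeta,t)$ be a cutoff function which equals $1$ on $P_{1/2}$ and is supported where $|\zeta|<\frac34$ and $t>-\frac12$. By \eqref{eq:stages}, $|\nabla\chi|+|\Box\chi|\leq C$. Thus $\chi^2|\nabla x|^2+A|x|^2$ is a subsolution of the heat equation for large $A$. It is bounded on $\{r=\frac12\}$ by (F3), so the maximum principle applies.
\end{proof}

\begin{Proposition}\label{prop:curvature}
For $x$ near $p$,
\[
|\Rm|(x,t)\leq\frac{C}{\tau\big(|x|^\beta+\rho(\pi(x),t)^{1-\frac2n}\big)^2}.
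\]
\end{Proposition}

\begin{proof}
Run the iteration with $y=\pi(x)$. Stop at the first stage $k$ at which our point satisfies $r\geq\vartheta/10$, or at $k=\bar k$ if there is no such stage. The point then lies in $P_{1/4}$, and $\vartheta^k\geq c(|x|^\beta+\sigma_0)$. It suffices to bound the curvature of $dd^c\phi_k$ there.

In the first case, this follows from (F3). In the second case $\sigma_k\asymp1$, so the hypersurface belongs to a compact family of smooth ones. By Lemma \ref{lem:bernstein} and \eqref{eq:stages}, the metric is bounded below and has bounded volume form on $P_{1/2}$. It is therefore uniformly equivalent to the Euclidean metric, and \cite{ShW} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) This is Lemma \ref{lem:metric} and Proposition \ref{prop:product}. No subsequence is needed, because the limit is unique.

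\smallskip
(ii), (iii) For $p\in\Crit(\pi)$, write $\rho_p=\rho(\pi(p),t)$ and define
\begin{equation}\label{eq:Qp}
Q_p(t)=\tau^{-1}\rho_p^{-2+\frac4n}.
\end{equation}
By Corollary \ref{cor:rho}, $c\tau^{-2+\frac2n}\leq Q_p\leq C_\eta\tau^{-2+\frac2n-\eta}$.

Let $x$ be near $p$. Since $\rho$ is $1$-Lipschitz, either $\rho(\pi(x),t)\geq\frac12\rho_p$, or $|x|^2\geq|q(x)|\geq c\rho_p$. In the second case $|x|^\beta\geq c\rho_p^{1-2/n}$, because $\frac\beta2\leq1-\frac2n$. Proposition \ref{prop:curvature} and (i) therefore give
\[
\sup_M|\Rm|\leq C\max_pQ_p .
\]

Given $t_i\nearrow T$, run the iteration with $y=\pi(p)$. Then $a=0$ at every stage, and $\bar k_i\to\infty$. By \eqref{eq:stages}, the metric at the last stage is $Q_p(t_i)\omega$ up to a bounded factor. The corresponding hypersurfaces subconverge to some $\mathcal X_{0,\epsilon}\cong\C^n$ with $\epsilon\neq0$.

We use the coordinates of the last stage. For each fixed $j$, apply Lemma \ref{lem:bernstein} and \eqref{eq:stages} at stage $\bar k_i-j$. On sets exhausting $\C^n\times[-1,0]$, we obtain
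\begin{equation}\label{eq:growth}
|\nabla\zeta|\leq C,\qquad|\nabla x|\leq C(1+|\zeta|+r)^{\frac1\beta-1},\qquad(dd^c\phi)^n\asymp dV .
\end{equation}
By \cite{ShW}, the flows subconverge smoothly on $\C^n$. The limit flow is scalar flat by \eqref{eq:JS}, so it is a static Ricci-flat metric $\omega_\infty$. This metric is complete, because the proper function $(1+|\zeta|^{2/\beta}+|x|^2)^{\beta/2}$ is Lipschitz by \eqref{eq:growth}. It has Euclidean volume growth by Perelman's noncollapsing theorem.

We next identify its tangent cones at infinity. Any such cone $\mathcal C$ is a subsequential limit of $\vartheta^{2j}\omega_\infty$. By \eqref{eq:delta}, in the coordinates coming from stage $\bar k_i-j$, this metric has a potential within $2^{-j/8}\delta_0$ of $\Psi$. By (F3) and Lemma \ref{lem:bernstein}, these coordinates converge to a locally Lipschitz map $(\zeta,x):\mathcal C\to\C\times A_1$. This map is a Riemannian isometry from $\{x\neq0\}$ onto the regular part of $\C\times A_1$.

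In the limit, the set $\{r<\eta,\ |\zeta|<A\}$ has volume at most $CA^2\eta^{2m}$. By noncollapsing, $\{x\neq0\}$ is dense in $\mathcal C$. Its complement meets the smooth part of $\mathcal C$ in a proper analytic subset, and removing such a subset does not change the length metric. By \cite{CC}, $\mathcal C$ is the completion of its smooth part in the length metric. Hence $\mathcal C=\C\times A_1$.

By Theorem \ref{thm:CY}, $\omega_\infty$ is a multiple of $\omega_{\CY}$ up to biholomorphism. This metric is not flat, and the sequence $t_i$ was arbitrary. Therefore $\sup_M|\Rm|\geq cQ_p$, which completes the proof of (ii) and (iii).
\end{proof}

\end{document}
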